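# Twistless KAM tori in convex hamiltonian systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider analytic quasi integrable hamiltonians that are convex in the actions, with a hessian that may have any rank and may vanish. We show that a single motion with diophantine rotation vector forces the KAM tori to fill phase space up to a volume $\mu^{c/\log\log(1/\mu)}$, where $\mu$ is the size of the perturbation. Neither $c$ nor the threshold on $\mu$ depends on the twist. The rate is optimal, and the statement is false without convexity. The same argument proves Herman's conjecture on diophantine tori, in every dimension, for hamiltonians convex in the actions. We also extend the persistence of the torus with a given frequency, uniformly in the twist, from the quadratic kinetic energy of Thirring's model to all convex analytic kinetic energies with bounded hessian.

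## §1 Introduction

Gallavotti [G1] studied the Thirring model [T],
$$H=\omega\cdot A+\tfrac12J^{-1}A\cdot A+\mu f(\alpha). \tag{1.1}$$
He proved that the torus with diophantine frequency $\omega$ persists below a threshold which depends on the inertia moments only through a lower bound $J\ge J_0$. The twist $\det J^{-1}$ may therefore be zero. The proof was simplified, and an extra arithmetic hypothesis removed, in [G2], [GG], [GM]. An angle dependent quadratic term of rank one and non zero average is treated in [CJ]. In all these results the kinetic energy is quadratic.

For other kinetic energies the available theorems assume some non degeneracy, and their constants depend on it. Rüssmann's theorem [R] requires that the frequency map not lie in a hyperplane. The frequency preserving theorems of [XL], [DLZ] require a non zero topological degree.

Herman [H] conjectured that near a diophantine torus of an analytic system no such assumption is needed to have a positive measure of invariant tori. This is known with two degrees of freedom, and when the Birkhoff normal form is non degenerate or totally degenerate, see [EFK]. In the remaining cases one knows that the torus is not isolated ([EFK], see also [GS]), and that most nearby motions are close to quasi periodic for doubly exponentially long times [BF]. The preprint [Y] announces a proof of the version for elliptic fixed points.

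We show that convexity, however degenerate, can replace the twist. We take $d\ge2$ rotators, with $(A,\alpha)\in\mathbb R^d\times T^d$ and $T^d=(\mathbb R/2\pi\mathbb Z)^d$, and consider three models, each containing (1.1):
$$\begin{aligned}
1)\quad&H=h(A)+\mu f(A,\alpha),\\
2)\quad&H=\omega\cdot A+K(A,\alpha)+\mu f(\alpha),\qquad K=O(|A|^2),\\
3)\quad&H=h(A)+\mu f(\alpha).
\end{aligned}\tag{1.2}$$

For integer vectors $|\nu|=\sum|\nu_i|$. Other vectors carry the maximum norm, and matrices the associated operator norm. Let $q(x,r)$ be the closed real cube with centre $x$ and half side $r$, and $D(x,r)$ the open complex polydisc. Let $T_s=\{|\mathrm{Im}\,\alpha|<s\}$ and $W(x,r,s)=D(x,r)\times T_s$. We fix $0<\rho\le1$ and set $Q=q(0,1)$, $Q_\rho=\bigcup_{x\in Q}D(x,\rho)$. Hamiltonians and canonical maps are real for real arguments.

A vector $\omega$ is *$(\gamma,\tau)$-diophantine* if $|\omega\cdot\nu|\ge\gamma|\nu|^{-\tau}$ for all $\nu\in\mathbb Z^d\setminus\{0\}$. A *KAM torus* is an analytic invariant lagrangian graph over $T^d$, parametrized by angles $\psi$ with $\alpha-\psi$ periodic, on which the motion is $\psi\to\psi+\Omega t$ with $\Omega$ diophantine.

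A *virtual motion* is a curve $(A(t),\alpha(t))\in Q\times\mathbb R^d$, $t\ge0$, with $A(t)$ continuous, that satisfies only the equation $\dot\alpha=\partial_AH$. Its *rotation vectors* are the limit points of $\alpha(t)/t$ as $t\to\infty$. For model 1) we suppose:

**Hypothesis H:** *$h$ and $f$ are holomorphic and bounded by $1$ on $Q_\rho\times T_\rho$, and $H(\cdot,\alpha)$ is convex on $Q$ for every real $\alpha$.*

**Hypothesis H':** *for each $\nu\ne0$, some virtual motion has a rotation vector $\omega$ with $|\omega\cdot\nu|\ge\gamma|\nu|^{-\tau}$.*

Hypothesis H' holds if one true motion in $Q\times T^d$ has a $(\gamma,\tau)$-diophantine rotation vector. In model 3) it holds if $\nabla h(A_0)$ is $(\gamma,\tau)$-diophantine at one point $A_0\in Q$, since we can take $A(t)\equiv A_0$. Some hypothesis of this kind is needed: if $\omega\cdot\nu=0$, then $\omega\cdot A+\mu\cos\nu\cdot\alpha$ has no KAM torus.

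**Theorem 1** *(Twistless KAM for convex systems): There are $\mu_0,c>0$, depending only on $d,\rho,\gamma,\tau$, such that, if model 1) satisfies H and H' and $0<\mu\le\mu_0$, the KAM tori cover $Q\times T^d$ except for a set of volume at most*
$$\exp\Big(-c\,\frac{\log(1/\mu)}{\log\log(1/\mu)}\Big).\tag{1.3}$$

**Theorem 2** *(Neighbourhood of a diophantine torus): In model 2) let $|\omega|\le1$ and let $\omega$ be $(\gamma,\tau)$-diophantine. Let $K,f$ be holomorphic on $W(0,\rho,\rho)$ with $|K|\le|A|^2$ and $|f|\le1$, and let $K$ be convex in the real variable $A$. There are $R_0,a>0$, depending only on $d,\rho,\gamma,\tau$, such that for $0<R\le R_0$ and $|\mu|\le R^2$ the KAM tori cover $q(0,R)\times T^d$ except for a fraction at most $\exp(-R^{-a})$ of its volume.*

**Theorem 3** *(Prefixed frequency): In model 3) let $h$ be convex on $\mathbb R^d$ and holomorphic for $|\mathrm{Im}\,A|<\rho$, with $|\partial^2h|\le J_0^{-1}$ there. Let $f$ be holomorphic and bounded by $1$ on $T_\rho$. There is $\mu_0>0$, depending only on $d,\rho,J_0,\gamma,\tau$, such that for $|\mu|\le\mu_0$ every $(\gamma,\tau)$-diophantine vector in $\nabla h(\mathbb R^d)$ is the frequency of a KAM torus.*

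**Theorem 4** *(Optimality): Fix a diophantine $\omega$ with $\sum|\omega_i|\le\frac14$. For every small $\mu>0$ there are two systems of type 3), with $h,f$ holomorphic and bounded by $1$ on $Q_\rho\times T_\rho$ and $\nabla h(0)=\omega$, such that:*

*(a) in the first, $h$ is convex and the points of $Q\times T^d$ not on KAM tori have volume at least $\exp\big(-C\log(1/\mu)/\log\log(1/\mu)\big)$, with $C$ independent of $\mu$;*

*(b) in the second, $h$ is not convex and $Q\times T^d$ contains no invariant graph over $T^d$.*

**Remarks:**

1) An analytic invariant lagrangian graph with diophantine linear flow can be brought to $A=0$ by a canonical map affine in the actions, and such maps preserve convexity. So Theorem 2 with $\mu=0$ proves Herman's conjecture for such graphs whenever $H$ is convex in the actions. The exponential estimate has the same form as the one obtained in [BF] for a non degenerate normal form.

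2) Theorem 2 also covers Thirring's general model, $K=\frac12J^{-1}(\alpha)A\cdot A$, for every analytic positive semidefinite matrix $J^{-1}(\alpha)$.

3) Theorem 3 contains the existence statement of [G1]. It does not assert analyticity in $\mu$, and it cannot: in this generality the perturbation series may fail to exist even formally (§6, C).

4) In Theorems 1 and 2 the threshold and the volume are uniform in $H$. The diophantine constants of the individual tori are not claimed to be uniform. Theorem 4(a) concerns tori that are graphs and does not count secondary tori.

5) Theorem 1 is a dynamical counterpart of the fact that an analytic manifold with one diophantine point has almost all its points diophantine, see [K].

The construction in §2 is Arnold's [A], with many averaging steps grouped together as in [Nei], [P]. The new ingredient is in §3. If a resonance holds throughout a small region, convexity forces the resonant angle to depend on $\alpha$ alone. Analyticity then spreads the resonance to all of phase space, which contradicts H'.

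## §2 Recursive construction of the tori

In this section we use neither convexity nor H'. We use only $|f|\le1$ and a bound $|\partial^2h|\le M-1$ on $Q_{\rho/2}$. In §2–§4, $C$ and $c$ denote positive constants depending only on $d,\rho,\gamma,\tau$, unless otherwise stated. The numbers $\ell,L$ are always larger than such a constant.

The following averaging lemma is proved in Appendix A1.

**Lemma 1.** *There is $p=p(d)$ with the following property. Let $0<r,\kappa\le1$ and $1/\ell<s\le1$. Let $N(I)$ and $R(I,\psi)$ be holomorphic on $W(x,4r,s)$, with $|R|\le\varepsilon$ and $|\nu\cdot\nabla N|\ge\kappa$ for $0<|\nu|\le\ell^4$. Suppose that*
$$\lambda\equiv\ell^p\varepsilon/(\kappa r^2)\le1 .$$
*Then there is a holomorphic exact canonical map $\Phi:W(x,2r,s-1/\ell)\to W(x,4r,s)$ such that $(N+R)\circ\Phi=N'(I)+R'(I,\psi)$, with*
$$\begin{gathered}|R'|\le e^{-\ell^2},\qquad|\Phi-\mathrm{id}|\le\lambda r,\qquad|\partial\Phi-1|\le\lambda,\\ |\nabla(N'-N)|\le\lambda\kappa\ell^{-5},\qquad|\partial^2(N'-N)|\le\lambda.\end{gathered}\tag{2.1}$$

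**Definition 1.** A *chart of order $\ell$* consists of a cube $q=q(x,r)$, with $e^{-\ell}\le r\le1$, and a holomorphic exact canonical map $\Psi$ from $W(x,2r,\frac\rho2+\frac1\ell)$ into the domain of $H$. We require that $H\circ\Psi=N(I)+R(I,\psi)$ and that, on this set,
$$\begin{gathered}|R|\le e^{-\ell^2},\qquad|\partial^2N|\le M-\tfrac1\ell,\qquad|\Psi-\mathrm{id}|,\ |\partial\Psi-1|\le\tfrac\rho{20}-\tfrac1\ell,\\ |\nu\cdot\nabla N|\ge e^{-\ell}\quad\text{for }0<|\nu|\le\ell^4.\end{gathered}\tag{2.2}$$
The *tube* of the chart is $\Psi(q\times T^d)$. The map $\Psi$ is injective, so the tube has volume $(2\pi)^d|q|$.

Write $\Psi=(A(I,\psi),\alpha(I,\psi))$. By (2.2) and the contraction principle, the equation $\alpha=\alpha(I,\psi)$ has a solution $\psi=\vartheta(I,\alpha)$ holomorphic on $W(x,2r,\rho/3)$. Set $P(I,\alpha)=A(I,\vartheta(I,\alpha))$. Since $\Psi$ is exact, there is a function $u(I,\alpha)$, periodic in $\alpha$, such that
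$$P=I+\partial_\alpha u,\qquad\vartheta=\alpha+\partial_Iu,\qquad H(P(I,\alpha),\alpha)=N(I)+\mathcal E(I,\alpha).\tag{2.3}$$
Here $|\mathcal E|\le e^{-\ell^2}$, $|\partial_IP-1|\le\frac1{10}$ and $|\partial_\alpha\vartheta|\le2$.

We call *datum of precision $L$* either of the following:

- a chart of order $\ell$, with $L=\ell^2$;
- the *initial datum* $q=Q$, $\Psi=\mathrm{id}$, $N=h$, $R=\mu f$, with $L=\log(1/\mu)$.

In both cases $|R|\le e^{-L}$. A point $x'\in q$ is *good* if
$$|\nu\cdot\nabla N(x')|\ge2e^{-L/10}\qquad\text{for }0<|\nu|\le L^4.\tag{2.4}$$

**Lemma 2.** *Let $x'$ be a good point of a datum of precision $L$, and let $e^{-L/5}\le r'\le2e^{-L/5}$. Then there is a chart $\Psi\circ\Phi$ of order $L$ on the cube $q(x',(1-e^{-L/4})r')$. It satisfies $|\Phi-\mathrm{id}|\le e^{-L/3}r'$ and $|\nabla N'-\nabla N|\le e^{-L/3}$.*

*Proof.* On $D(x',4r')$ the divisors in (2.4) are at least $2e^{-L/10}-4ML^4r'\ge e^{-L/10}$. We apply Lemma 1 with $L$ in place of $\ell$, $\varepsilon=e^{-L}$ and $\kappa=e^{-L/10}$. This gives $\lambda\le L^pe^{-L/2}\le e^{-L/3}$.

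By (2.1) the new divisors are at least $\kappa/2\ge e^{-L}$. The bounds on $\partial^2N$, $\Psi-\mathrm{id}$ and $\partial\Psi-1$ increase by at most $2\lambda$, and the strip loses $1/L$. These changes are allowed by (2.2), because $2\lambda\le1/\ell-1/L$ and $1/\ell\ge2/L$. For the initial datum there is more room still. ∎

We call the new chart a *child* of the datum.

**Lemma 3.** *Consider an infinite sequence of charts $(q_j,\Psi_j,N_j)$ of orders $\ell_j$, each a child of the preceding one, and let $I\in\bigcap q_j$. Then $\Psi_j(I,\cdot)$ converges to the parametrization of an analytic invariant lagrangian graph $\mathcal T_I$. The motion on it is $\psi\to\psi+\Omega(I)t$, where*
$$|\Omega(I)-\nabla N_j(I)|\le2e^{-\ell_j^2/3}.\tag{2.5}$$

*Proof.* We have $\ell_{j+1}=\ell_j^2$. By Lemma 2, $\Psi_j(I,\cdot)$ converges uniformly on $T_{\rho/2}$, and $\nabla N_j(I)$ converges as in (2.5). The limit is a lagrangian graph by (2.2) and (2.3). The hamiltonian vector field $X_H$ satisfies
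$$X_H\circ\Psi_j=\partial_\psi\Psi_j\,\nabla N_j+O(e^{\ell_j-\ell_j^2})$$
at the points $(I,\psi)$ with $\psi$ real. Passing to the limit gives the invariance. ∎

## §3 The rigidity mechanism

We must show that most points are good. Our tool is a classical consequence of Cartan's lemma (see [NSV] for sharper forms), proved in Appendix A2.

**Lemma 4.** *Let $0<\sigma\le1$ and $m\ge1$. Let $F$ be holomorphic and bounded by $1$ on the complex $\sigma r$-neighbourhood of $q=q(x,r)$, with $\max_q|F|\ge e^{-m}$. Then, with $C=C(d,\sigma)$, for all $\delta>0$,*
$$|\{I\in q:\ |F(I)|\le\delta\}|\le C\,\delta^{1/(Cm)}|q|.$$

We therefore need a lower bound on the maximum of $\nu\cdot\nabla N$ in each chart. Define a seminorm on $\mathbb R^d$ by
$$\|v\|_H=\inf_{g\in C^1(T^d)}\ \max_{Q\times T^d}\big|(v+\partial g(\alpha))\cdot\partial_AH(A,\alpha)\big|.\tag{3.1}$$
Along a virtual motion, $(v+\partial g)\cdot\partial_AH$ is the time derivative of $v\cdot\alpha+g(\alpha)$. Hence every rotation vector $\omega$ satisfies $|v\cdot\omega|\le\|v\|_H$. In particular H' gives
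$$\|\nu\|_H\ge\gamma|\nu|^{-\tau}.\tag{3.2}$$

**Lemma 5.** *Assume H, and consider a chart of order $\ell$ whose tube lies in $Q\times T^d$. Let $|v|\le1$ and $\|v\|_H\ge e^{-m}$, with $m\ge1$. Let $q'\subset q$ be a cube of half side at least $e^{-t}$, with $t\ge\ell$. Then*
$$\delta\equiv\max\Big(\max_{q'}|v\cdot\nabla N|,\ e^{-\ell^2}\Big)\ge e^{-Cmt}.\tag{3.3}$$

*Proof.* We may suppose $\delta\le1$. We write $X\lesssim Y$ for $|X|\le e^{Ct}Y$. Unless otherwise stated, $I\in q'$ and the angles are real.

Since $|N|\le3$ and $r\ge e^{-\ell}$, Cauchy's inequalities show that the derivatives of $N$ of order at most three are $\lesssim1$. The $I$-derivatives of $\mathcal E$ of order at most two are $\lesssim\delta$.

Put $F=v\cdot\nabla N$. Taylor's formula, with an increment $e^{-t}\delta^{1/2}$ inside $q'$, gives
$$\nabla F\lesssim\delta^{1/2}.\tag{3.4}$$

*1) The differentiated Hamilton–Jacobi equation.* Define
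$$V=\partial_AH(P,\alpha),\qquad S=\partial_A^2H(P,\alpha),\qquad w=\partial_\alpha(v\cdot\vartheta),\qquad\eta_i=\partial_{I_i}(v\cdot\vartheta).$$
The points $(P,\alpha)$ lie in the tube, so $0\le S\le C$ by H.

By (2.3), $\partial_{I_i}P=\partial_\alpha\vartheta_i$. Differentiating the last equation in (2.3) we get
$$V\cdot\partial_\alpha\vartheta_i=\partial_{I_i}(N+\mathcal E),\qquad\text{hence}\qquad V\cdot w=F+v\cdot\partial_I\mathcal E\lesssim\delta.\tag{3.5}$$
Differentiating the identity for $V\cdot w$ once more,
$$V\cdot\partial_\alpha\eta_i+\partial_\alpha\vartheta_i\cdot Sw=\partial_{I_i}(F+v\cdot\partial_I\mathcal E).$$

We now use $\psi=\vartheta(I,\alpha)$ as the angle variable, at fixed $I$. As functions of $\psi$, the $\eta_i$ are periodic, holomorphic on $T_{\rho/4}$, and $\lesssim1$ there. By (3.5), $V\cdot\partial_\alpha=(\nabla N+\partial_I\mathcal E)\cdot\partial_\psi$. Together with (3.4) this gives
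$$\nabla N\cdot\partial_\psi\eta_i+\partial_\alpha\vartheta_i\cdot Sw\lesssim\delta^{1/2}.\tag{3.6}$$

*2) Use of convexity.* Multiply (3.6) by $v_i$, sum over $i$, and take the average $\langle\cdot\rangle$ over $\psi$. The first term disappears, and we obtain $\langle w\cdot Sw\rangle\lesssim\delta^{1/2}$. (The underlying formula for the hessian of $N$ is familiar in weak KAM theory [E].)

Because $0\le S\le C$, we have $|Sw|^2\le C\,w\cdot Sw$. Therefore
$$\langle|Sw|\rangle\lesssim\delta^{1/4}.\tag{3.7}$$
This is the only step of the proof that uses convexity.

*3) The resonant angle is almost independent of the actions.* Let $\hat\eta_{i,k}$ be the Fourier coefficients of $\eta_i$ in $\psi$. By (3.6) and (3.7), $(k\cdot\nabla N)\,\hat\eta_{i,k}\lesssim\delta^{1/4}$.

For $0<|k|\le\ell^4$ the divisors are at least $e^{-\ell}$, so $\hat\eta_{i,k}\lesssim\delta^{1/4}$. For $|k|>\ell^4$ analyticity gives $\hat\eta_{i,k}\lesssim e^{-\rho|k|/4}$, and the sum of $|k|e^{-\rho|k|/4}$ over these modes is less than $e^{-\ell^2}\le\delta$. Hence $\partial_\psi\eta_i\lesssim\delta^{1/4}$.

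Since $\partial_{I_i}w=\partial_\alpha\eta_i$, it follows that, if $x'$ is the centre of $q'$,
$$w(I,\alpha)-w(x',\alpha)\lesssim\delta^{1/4}.\tag{3.8}$$

*4) Propagation to all actions.* Consider
$$G(A,\alpha)=w(x',\alpha)\cdot\partial_AH(A,\alpha).$$
For each real $\alpha$ this function is holomorphic in $A$ on all of $Q_{\rho/2}$, and bounded there by $C$.

By (2.3), $w(x',\cdot)=v+\partial g$ with $g$ periodic. So (3.1) provides an $\alpha_*$ with $\max_Q|G(\cdot,\alpha_*)|\ge e^{-m}$.

On the other hand, (3.5) and (3.8) give $G(P(I,\alpha_*),\alpha_*)\lesssim\delta^{1/4}$ for all $I\in q'$. The set $P(q',\alpha_*)$ lies in $Q$, and it has volume at least $e^{-dt}$ because $|\partial_IP-1|\le\frac1{10}$. Lemma 4, applied on $Q$ to $G(\cdot,\alpha_*)/C$, yields
$$e^{-dt}\le C\big(e^{Ct}\delta^{1/4}\big)^{1/(Cm)}.$$
This implies (3.3). ∎

## §4 Measure of the tori

**Proposition.** *Assume H and H', and consider a chart of order $\ell$ whose tube lies in $Q\times T^d$. Then the KAM tori cover the tube except for a fraction at most $\exp(-c\ell/\log\ell)$ of its volume.*

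*Proof.*

*1) One generation.* Let $L=\ell^2$. Divide $q$ into equal cubes, called *tiles*, of half side $r'\in[e^{-L/5},2e^{-L/5}]$. Each tile with a good centre carries a child, by Lemma 2.

The cube of a child is its tile shrunk by the factor $1-e^{-L/4}$, while $\Phi$ moves points by at most $e^{-L/3}r'$. So the tubes of the children are disjoint and lie in the tube of the parent.

If the centre of a tile is not good then, for some $0<|\nu|\le L^4$,
$$|\nu\cdot\nabla N|\le3e^{-L/10}\quad\text{on the whole tile}.\tag{4.1}$$
By (3.2), Lemma 5 applies to $v=\nu/|\nu|$ with $m=C\log\ell$, $t=\ell$ and $q'=q$. Since $e^{-\ell^2}<e^{-C\ell\log\ell}$, it gives
$$\max_q|\nu\cdot\nabla N|\ge e^{-C\ell\log\ell}.$$
Also $|\nu\cdot\nabla N|\le e^{C\ell}$ on $D(x,3r/2)$. By Lemma 4, the inequality in (4.1) holds on a fraction of $q$ at most $C\exp(-c\ell^2/(\ell\log\ell))$.

There are at most $(2L^4+1)^d$ vectors $\nu$, and the shrinking costs a fraction at most $de^{-L/4}$. So the children fill the parent up to a fraction $\exp(-c\ell/\log\ell)$.

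*2) All generations.* We repeat the construction, obtaining generations of charts of orders $\ell_j=\ell^{2^j}$. Let $X_j$ be the union of the tubes of generation $j$. Let $\mathcal I$ be the set of the $I$ that lie in a cube of every generation. The compact sets $X_j$ decrease. Their intersection $X$ misses a fraction of the initial tube at most
$$\sum_j\exp(-c\ell_j/\log\ell_j)\le2\exp(-c\ell/\log\ell).$$

A point of $X$ determines a nested sequence of charts, and it can be written as $\Psi_j(I_j,\psi_j)$ with $I_j\in q_j$. The $I_j$ converge to some $I\in\mathcal I$, and a subsequence of the $\psi_j$ converges. The $\Psi_j$ are uniformly Lipschitz, so the point lies on the torus $\mathcal T_I$ of Lemma 3.

*3) Almost all frequencies are diophantine.* In this step the constants may depend on $H$. Let $Z$ be the kernel of the seminorm (3.1). Since $\Omega(I)$ is the rotation vector of a motion in $Q\times T^d$, it lies in $Z^\perp$. By compactness there is $m\ge1$ with $\|v\|_H\ge e^{-m}$ for all $v\in Z^\perp$, $|v|=1$. Fix an integer $B\ge Cm$, with the $C$ of (3.3).

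We claim that, for some $b>0$, for all such $v$ and all small $\delta$,
$$|\{I\in\mathcal I:\ |v\cdot\Omega(I)|\le\delta\}|\le C\delta^b.\tag{4.2}$$
Let $j$ be the largest index with $4B\ell_j\le\log(1/\delta)$, and set
$$t=\min\Big(\frac{\log(1/\delta)}{2B},\ \frac{\ell_j^2}{10B}\Big).$$
For small $\delta$ we have $t\ge2\ell_j$ and $t\ge\log(1/\delta)/(40B^2)$.

Divide each cube of generation $j$ into cubes $q'=q(x',r')$ with $e^{-t}\le r'\le2e^{-t}$, and put $F=v\cdot\nabla N_j$. Lemma 5 gives $\max_{q'}|F|\ge e^{-Bt}$.

The function $F$ is bounded by $Ce^{\ell_j}$ on $D(x',e^{-\ell_j}/2)$. Hence on $D(x',2r')$ it differs from its Taylor polynomial of degree $4B$ by at most $Ce^{-2Bt}$. All norms on polynomials of degree at most $4B$ are equivalent, so
$$\sup_{D(x',2r')}|F|\le C\max_{q'}|F|.$$

By (2.5), the points of the set in (4.2) satisfy $|F|\le2e^{-2Bt}$. By Lemma 4 they occupy a fraction at most $Ce^{-ct}$ of each $q'$. This proves (4.2).

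Let $\nu^\perp$ be the orthogonal projection of $\nu$ on $Z^\perp$. Then $\nu\cdot\Omega=\nu^\perp\cdot\Omega$, and
$$C|\nu^\perp|\ge\|\nu^\perp\|_H=\|\nu\|_H\ge\gamma|\nu|^{-\tau}.$$
By (4.2), for large $|\nu|$ the inequality $|\nu\cdot\Omega(I)|\le|\nu|^{-\tau-(d+1)/b}$ holds on a set of measure at most $C|\nu|^{-d-1}$. By the Borel–Cantelli lemma, $\Omega(I)$ is diophantine for almost every $I\in\mathcal I$.

Finally, the tori with exceptional $I$ have zero volume. Indeed, cover the exceptional set by an open set $U$ of arbitrarily small measure. The maximal cubes of our construction contained in $U$ are disjoint and cover the exceptional set. Their tubes contain the corresponding tori and have total volume at most $(2\pi)^d|U|$. ∎

**Proof of Theorem 1.** Let $L=\log(1/\mu)$. Taking $g=0$ in (3.1) and using (3.2), we get, for $0<|\nu|\le L^4$,
$$\max_Q|\nu\cdot\nabla h|\ge\gamma|\nu|^{-\tau}-C\mu|\nu|\ge L^{-C}.$$
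We tile $Q$ as in step 1) above and apply Lemma 4 with $m=C\log L$. The children of the initial datum then fill $Q\times T^d$ up to a fraction $\exp(-cL/\log L)$. They are charts of order $L$ with tubes in $Q\times T^d$. The Proposition, applied to each of them, gives (1.3). ∎

**Proof of Theorem 2.** Put $\varepsilon=8R/\rho$ and $B=\max(5,2d)$. Up to a rescaling of actions and time, the system has the hamiltonian
$$\tilde H(A,\alpha)=\frac{H(\varepsilon A,\alpha)}{B\varepsilon}=\frac{\omega\cdot A}{B}+\varepsilon\tilde f(A,\alpha).$$
For small $R$ we have $|\tilde f|\le1$ on $Q_\rho\times T_\rho$, so H holds. The virtual motion $A\equiv0$ has rotation vector $\omega/B$, so H' holds with $\gamma/B$ in place of $\gamma$.

Apply Lemma 1 with $N=\omega\cdot A/B$, $x=0$, $r=\rho/4$, $s=\rho$ and
$$\ell=\varepsilon^{-1/(p+4\tau+2)},\qquad\kappa=\min(1,\gamma/B)\,\ell^{-4\tau}.$$
Then $\lambda\le C\ell^{-2}$, and we obtain a chart of order $\ell$ on $q(0,\rho/4)$.

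Its map is $C^1$-close to the identity. Hence its tube lies in $Q\times T^d$ and contains $q(0,\rho/8)\times T^d$, which is $q(0,R)\times T^d$ in the original variables. The Proposition gives the claim for any $a<1/(p+4\tau+2)$. ∎

## §5 Tori with a prefixed frequency

We prove Theorem 3. Here the constants may also depend on $J_0$. We may suppose that $\mu>0$, $h(0)=0$ and $\nabla h(0)=\omega$. We use the effective hamiltonian of weak KAM theory, in the form given in [CIPP]:
$$\bar H(I)=\inf_{u\in C^1(T^d)}\ \max_\alpha H(I+\partial u(\alpha),\alpha).$$
For every $u_0\in C^1(T^d)$,
$$\min_\alpha H(I+\partial u_0,\alpha)\le\bar H(I)\le\max_\alpha H(I+\partial u_0,\alpha).\tag{5.1}$$
The first inequality follows by evaluating at a critical point of $u-u_0$. In particular $|\bar H-h|\le\mu$. The function $\bar H$ is convex and finite, hence continuous.

*1) The function $\bar H(I)-\omega\cdot I$ has a minimum.* The function $h_1=h-\omega\cdot A$ is convex and non negative. Its zero set $Z_0$ is convex and contains $0$. By analyticity it contains the whole line through any two of its points, so it is a linear subspace.

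A finite convex function that is constant on a line is constant on every parallel line. So $h_1$ is invariant under translations by $Z_0$, and therefore so is $\bar H(I)-\omega\cdot I$.

On $Z_0^\perp$ the convex function $h_1$ vanishes only at $0$, so it tends to infinity. Since $|\bar H-h|\le\mu$, the function $\bar H(I)-\omega\cdot I$ attains its minimum at some point $x$.

*2) The point $x$ is good at every stage.* We start from the initial datum on $q(x,1)$. Consider any datum of precision $L$ whose cube has centre $x$. By (2.3) and (5.1), $|\bar H-N|\le e^{-L}$ on this cube. Hence, for $x+y$ in the cube,
$$N(x+y)-N(x)\ge\omega\cdot y-2e^{-L}.$$
Take $y$ equal to $\pm e^{-L/2}$ times a coordinate vector, and use $|\partial^2N|\le M$. We get
$$|\nabla N(x)-\omega|\le(M+2)e^{-L/2}.\tag{5.2}$$
Therefore, for $0<|\nu|\le L^4$ and $L$ large,
$$|\nu\cdot\nabla N(x)|\ge\gamma L^{-4\tau}-(M+2)L^4e^{-L/2}\ge2e^{-L/10}.$$
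So $x$ is good, and Lemma 2 gives a child with centre $x$. The recursion never stops. Lemma 3 yields a torus, whose frequency is $\omega$ by (5.2). ∎

## §6 Examples

In A) and B) we prove Theorem 4. We write $y=\nu\cdot\alpha$. Note that $|\omega\cdot A|\le\frac12$ on $Q_\rho$.

**A) The rate.** Let $L=\log(1/\mu)$. Dirichlet's theorem gives $\nu$ with $0<|\nu|\le L$ and $0<-\omega\cdot\nu\le C/L$. Let $n$ be the euclidean unit vector along $\nu$, and set
$$\theta=-\omega\cdot n,\qquad\omega'=\omega+\theta n,\qquad m=\Big\lfloor\frac{\log L}{2\log(36d)}\Big\rfloor,\qquad b=\frac{4^m\theta}{4m}.$$
Thus $\omega'\cdot\nu=0$. Take
$$h=\omega'\cdot A+b\,(n\cdot A-\tfrac12)^{2m},\qquad f=e^{-\rho|\nu|}\cos y.$$
The function $h$ is convex and $\nabla h(0)=\omega$. On $Q_\rho$ its second term is at most $\theta(36d)^m\le CL^{-1/2}$. So for small $\mu$ we have $|h|\le1$ and $b\le1$.

Put $\lambda=\mu e^{-\rho|\nu|}\ge\mu^2$. Since $\omega'\cdot A$ is conserved, so is $E=b(n\cdot A-\frac12)^{2m}+\lambda\cos y$.

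On the set where $|n\cdot A-\frac12|\le\mu^{1/m}$ and $\cos y<0$ we have $E<\lambda$. A motion starting there never reaches $\cos y=1$, so $y$ stays bounded. This is impossible on a KAM torus, where $y$ grows like $\nu\cdot\Omega\,t$. The part of this set in $Q\times T^d$ has volume at least $c\mu^{1/m}\ge\exp(-CL/\log L)$. This proves (a).

**B) Failure without convexity.** Fix $\mu$ and let $\mu_1=\frac12\mu e^{-\rho}$. Choose $\xi>0$ such that $\xi\mu_1$ is a zero of the Bessel function of order $0$. Then
$$\int_0^{2\pi}\cos\xi(E-\mu_1\cos s)\,ds=0\qquad\text{for all }E.$$
Hence $\Pi(E,\alpha_2)=\int_0^{\alpha_2}\cos\xi(E-\mu_1\cos s)\,ds$ is periodic in $\alpha_2$, and $\Pi$, $\partial_E\Pi$ are bounded for real arguments.

By Dirichlet's theorem there are arbitrarily large vectors $\nu=(\nu_1,\nu_2,0,\dots,0)$ with $\omega\cdot\nu=O(|\nu|^{-1})$. The symbols $O(\cdot)$ refer to $|\nu|\to\infty$ at fixed $\mu$. Both $|\nu_1|$ and $|\nu_2|$ are of order $|\nu|$. Put
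$$\omega_2'=-\nu_1\omega_1/\nu_2,\qquad\epsilon=1/\omega_2-1/\omega_2'=O(|\nu|^{-2}).$$
Let $k$ be the inverse of the function $E\mapsto E/\omega_2'+\epsilon\,\xi^{-1}\sin\xi E$, and take
$$h=k(A_2)+\sum_{i\ne2}\omega_iA_i,\qquad f=\tfrac12e^{-\rho}\cos\alpha_2+\tfrac12e^{-\rho|\nu|}\cos y.$$
Then $\nabla h(0)=\omega$. As $|\nu|\to\infty$, $k(A_2)$ tends to $\omega_2A_2$ uniformly on bounded complex sets. So for large $\nu$ the function $h$ is holomorphic and bounded by $1$ on $Q_\rho$.

Let $\mu_2=\frac12\mu e^{-\rho|\nu|}$ and $E=k(A_2)+\mu_1\cos\alpha_2$. The equations of motion give
$$\dot A_1=\mu_2\nu_1\sin y,\qquad\dot E=k'(A_2)\,\mu_2\nu_2\sin y,\qquad\dot\alpha_2\,(1+\omega_2'\epsilon\,\partial_{\alpha_2}\Pi)=\omega_2'.$$
Therefore $Y=y+\nu_2\omega_2'\epsilon\,\Pi(E,\alpha_2)$ satisfies
$$Y-y=O(|\nu|^{-1}),\qquad\dot Y=\nu_1\omega_1+\nu_2\omega_2'+\nu_2\omega_2'\epsilon\,\partial_E\Pi\,\dot E=O(\mu_2).$$
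So during a time $6/(\mu_2|\nu_1|)$ the angle $y$ changes by $O(|\nu|^{-1})$.

For large $\nu$, a motion starting with $y=\pi/2$ keeps $\sin y\ge\frac12$ during this time. Its action $A_1$ then changes by at least $3$, so the motion leaves $Q\times T^d$. Every graph over $T^d$ contains points with $y=\pi/2$. This proves (b). ∎

**C) Absence of a perturbation series.** Let $d=2$, $f=\cos\alpha_1$, $\zeta=A_1^2+A_2^2$ and
$$h=\omega\cdot A+\tfrac12A_1^2+\tfrac1{10}\sin^2A_1\,\sin A_2+\frac{\zeta^2}{1+\zeta}.$$
Put $m=\min(1,\sqrt\zeta)$. The hessian of the last term is at least $m^2$ times the identity. The entries $11$, $12$, $22$ of the hessian of the third term are bounded by $\frac15$, $\frac m5$, $\frac{m^2}{10}$. So $h$ is convex, and Theorem 3 applies with $\rho=\frac12$, after dividing $f$ by a constant.

Suppose that the torus with frequency $\omega$ had a formal expansion $A=\mu a(\psi)+\dots$, $\alpha=\psi+O(\mu)$, with real periodic coefficients. We have $\dot\alpha_2-\omega_2=\frac1{10}A_1^2+O(|A|^3)$, and the average of this equation at order $\mu^2$ gives $\langle a_1^2\rangle=0$. But at order $\mu$ we have $\omega\cdot\partial_\psi a_1=\sin\psi_1$, a contradiction. So Theorem 3 cannot be obtained by bounding the coefficients of a power series in $\mu$, which is the method of [G1].

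## Appendix A1: The averaging lemma

We prove Lemma 1. Here $C$ depends only on $d$, and $p$ is chosen larger than all the exponents that occur. Let
$$n=\lceil\ell^2\rceil,\qquad b=1/(8n\ell),\qquad W_k=W(x,(4-kb)r,s-kb),\qquad\varepsilon_i=e^{-i}\varepsilon.$$
Suppose that after $i<n$ steps the hamiltonian is $N_i+R_i$ on $W_{4i}$, with $|R_i|\le\varepsilon_i$ and $|N_i-N|\le\sum_{k<i}\varepsilon_k\le2\varepsilon$.

On $W_{4i+1}$, Cauchy's inequality gives $|\nabla(N_i-N)|\le2\varepsilon/(br)$. Hence $|\nu\cdot\nabla N_i|\ge\kappa/2$ there, for $0<|\nu|\le\ell^4$.

Split $R_i=\langle R_i\rangle+R^\le+R^>$ into the Fourier modes $\nu=0$, $0<|\nu|\le\ell^4$ and $|\nu|>\ell^4$. Let $\chi$ be the zero average solution of $\nabla N_i\cdot\partial_\psi\chi=R^\le$. On $W_{4i+1}$,
$$|R^\le|\le\ell^C\varepsilon_i,\qquad|\chi|\le\ell^C\varepsilon_i/\kappa,\qquad|R^>|\le\varepsilon_i\sum_{|\nu|>\ell^4}e^{-b|\nu|}\le\varepsilon_i/6.$$
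The last bound uses $b\ge1/(16\ell^3)$.

On $W_{4i+2}$ the hamiltonian vector field of $\chi$ is bounded by $\ell^C\varepsilon_i/(\kappa r)\le br$. So its flow $\phi_i^t$, $0\le t\le1$, maps $W_{4i+4}$ into $W_{4i+2}$. Moreover $\frac d{dt}N_i\circ\phi_i^t=-R^\le\circ\phi_i^t$.

Setting $N_{i+1}=N_i+\langle R_i\rangle$, we find $(N_i+R_i)\circ\phi_i^1=N_{i+1}+R_{i+1}$, with
$$R_{i+1}=\int_0^1\big(R^\le\circ\phi_i^1-R^\le\circ\phi_i^t\big)dt+\big(\langle R_i\rangle\circ\phi_i^1-\langle R_i\rangle\big)+R^>\circ\phi_i^1.$$
By the mean value theorem, the first two terms together are bounded by $\ell^C\varepsilon_i^2/(\kappa r^2)\le\varepsilon_i/6$. Hence $|R_{i+1}|\le\varepsilon_i/3\le\varepsilon_{i+1}$, and the induction continues.

The map $\Phi=\phi_0^1\circ\dots\circ\phi_{n-1}^1$ is exact canonical and is defined on $W_{4n}\supset W(x,3r,s-\frac1{2\ell})$. There we have
$$|R_n|\le e^{-\ell^2},\qquad|N_n-N|\le2\varepsilon,\qquad|\Phi-\mathrm{id}|\le\ell^{C-p}\lambda r.$$
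Cauchy's inequalities give (2.1), with $N'=N_n$ and $R'=R_n$. ∎

## Appendix A2: Sublevel sets of analytic functions

We prove Lemma 4. By rescaling we may take $q=Q$. Let $x_0$ be a point of $Q$ where $|F|$ is maximal. In the coordinates $x_0+t(y-x_0)$, with $y\in\partial Q$ and $0\le t\le1$, the normalized volume is the product of $d\,t^{d-1}dt$ and a probability measure in $y$. So it suffices to bound the length of $\{t\in[0,1]:|\varphi(t)|\le\delta\}$, where $\varphi(t)=F(x_0+t(y-x_0))$.

Let $U_a$ denote the complex $a$-neighbourhood of $[0,1]$, and take $a=\sigma/2$. The function $\varphi$ is holomorphic and bounded by $1$ on $U_a$, and $|\varphi(0)|\ge e^{-m}$. Jensen's formula, applied after a conformal map of $U_a$ onto the unit disc, shows that $\varphi$ has $n\le Cm$ zeros $z_1,\dots,z_n$ in $U_{a/2}$.

Let $g=\varphi/\prod(t-z_i)$. The maximum principle gives $|g|\le(2/a)^n\le e^{Cm}$ on $U_a$, and $|g(0)|\ge e^{-Cm}$. Since $g$ has no zeros in $U_{a/2}$, Harnack's inequality gives $|g|\ge e^{-Cm}$ on $[0,1]$. Thus $|\varphi(t)|\le\delta$ implies $\prod|t-z_i|\le e^{Cm}\delta$.

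If $e^{Cm}\delta\ge1$, the claimed bound is trivial. Otherwise the set is empty when $n=0$. When $n\ge1$ we use Pólya's inequality: a monic polynomial of degree $n$ has modulus at most $\eta$ on a subset of $\mathbb R$ of length at most $4\eta^{1/n}$. The length is therefore at most $4(e^{Cm}\delta)^{1/n}\le C\delta^{1/(Cm)}$. ∎
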